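\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A_{\mathbb Q}}
\newcommand{\lp}{\lambda_\pi}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1}}
\newcommand{\step}[1]{\medskip\noindent{\sc #1}}
\newcommand{\done}{\hfill$\square$\medskip}

\title{Gowers uniformity of the coefficients\\ of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of results}

\subsection{Wilton's estimate and three-term progressions}

Let $\lambda(n)$ be the Fourier coefficients of a holomorphic cusp form for $SL_2(\Z)$, scaled to have bounded mean square, and write $e(\alpha)=e^{2\pi i\alpha}$. Wilton \cite{Wil} proved that
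$$
\sum_{n\le N}\lambda(n)e(n\alpha)\ll N^{1/2}\log N
$$
uniformly in $\alpha$. Miller \cite{Mil} obtained the bound $N^{3/4+\varepsilon}$ for cusp forms for $GL_3(\Z)$. Jiang, L\"u and Wang \cite{JLW} proved uniform cancellation on $GL_m$ for $m\ge4$, without the Generalized Ramanujan Conjecture (GRC).

By Parseval's identity, any uniform bound $o(N)$ implies that the sum of $\lambda(n)\lambda(n+d)\lambda(n+2d)$ over the three-term progressions in $[1,N]$ is $o(N^2)$. This argument does not extend to four terms. For irrational $\beta$, the sequences $e(\beta n^2)$, $e(-3\beta n^2)$, $e(3\beta n^2)$, $e(-\beta n^2)$ have small exponential sums, but their product along any four-term progression is $1$. We study the following question.

\medskip
{\it Do the coefficients of every cuspidal automorphic $L$-function of degree at least two cancel along four-term progressions? More generally, are they uniform in the sense of Gowers?}

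\subsection{Gowers uniformity for bounded multiplicative functions}

For $k\ge2$ and a finitely supported $f:\Z\to\C$, the Gowers norm \cite{Gow} is given by
\begin{equation}\label{Uk}
\|f\|_{U^k}^{2^k}=\sum_{n\in\Z}\ \sum_{h\in\Z^k}\ \prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(n+\omega\cdot h),
\end{equation}
where $\mathcal C$ is complex conjugation and $|\omega|=\omega_1+\cdots+\omega_k$. For an arithmetic function $f$ we put
$$
\|f\|_{U^k[N]}=N^{-(k+1)/2^k}\,\|f1_{[1,N]}\|_{U^k},
$$
so that $\|1\|_{U^k[N]}\asymp_k1$. Progressions of length four are governed by the norm $U^3$.

The M\"obius function satisfies $\|\mu\|_{U^k[N]}\to0$ for every $k$, by Green and Tao \cite{GT} and the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. Frantzikinakis and Host \cite{FH} extended this to all aperiodic multiplicative functions of modulus at most $1$. Matthiesen \cite{Mat} evaluated linear correlations for a class of unbounded multiplicative functions which are bounded at the primes. He and Wang \cite{HW} estimated correlations of automorphic coefficients with nilsequences. To pass from such correlations to Gowers norms, however, one needs a bounded function or a pseudorandom majorant. Without GRC, neither is available for a general automorphic $L$-function.

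\subsection{Gowers uniformity for automorphic $L$-functions}

Throughout, $m\ge2$, $\pi$ is a unitary cuspidal automorphic representation of $GL_m(\A)$, and
\begin{equation}\label{L}
L(s,\pi)=\sum_{n=1}^\infty\frac{\lp(n)}{n^s}=\prod_p\prod_{j=1}^m\Big(1-\frac{\alpha_\pi(p,j)}{p^s}\Big)^{-1},\qquad \sigma=\Re s>1 .
\end{equation}
Implied constants may depend on $\pi$. Rankin--Selberg theory gives $\sum_{n\le N}|\lp(n)|^2\ll N$. In general no higher moment is under control, and it is not even known that this mean square is spread over more than a sparse set of integers. Our main result holds nevertheless, with no hypothesis on $\pi$.

\head{Theorem 4.1.} {\it As $N\to\infty$, we have $\|\lp\|_{U^3[N]}\to0$ and $\|\mu\lp\|_{U^3[N]}\to0$.}

\medskip
Call four affine forms $\psi_i(x,y)=a_ix+b_iy+c_i$ with integer coefficients {\it independent in pairs} if $a_ib_j\ne a_jb_i$ for all $i\ne j$. Theorem 4.1 gives cancellation along any such forms, even when three of the four sequences are arbitrary. We write $\|f\|_2^2=\sum_n|f(n)|^2$.

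\head{Theorem 5.1.} {\it There is a function $\delta_\pi(N)\to0$ such that
$$
\bigg|\sum_{\substack{z\in\Z^2\\ 1\le\psi_1(z)\le N}}\lp(\psi_1(z))\prod_{i=2}^4f_i(\psi_i(z))\bigg|\le\delta_\pi(N)\,N^{1/2}\,\|f_2\|_2\|f_3\|_2\|f_4\|_2
$$
for all forms $\psi_1,\dots,\psi_4$ independent in pairs and all finitely supported $f_2,f_3,f_4:\Z\to\C$.}

\medskip
Corollary 5.2 is a version for convex regions. As a special case, for unitary cuspidal $\pi_1,\dots,\pi_4$ of any degrees $\ge2$,
\begin{equation}\label{4AP}
\sum_{n\le N}\sum_{d\le N}\lambda_{\pi_1}(n)\lambda_{\pi_2}(n+d)\lambda_{\pi_3}(n+2d)\lambda_{\pi_4}(n+3d)=o(N^2).
\end{equation}
For general representations of degree $m\ge3$ we know of no earlier improvement on the bound $O(N^2)$ given by Cauchy's inequality. Our results are qualitative: we obtain no rate of decay.

\subsection{Higher norms and the Generalized Ramanujan Conjecture}

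The order $3$ in Theorem 4.1 cannot be raised for all $m$ without new progress towards GRC, and uniformity of every order is equivalent to GRC at the finite places.

\head{Theorem 6.1.} {\it {\rm(i)} If $\|\lp\|_{U^k[N]}$ is bounded in $N$ for some $k\ge2$, then $|\alpha_\pi(p,j)|\le p^{(k+1)/2^k}$ for all $p,j$.

{\rm(ii)} We have $\|\lp\|_{U^k[N]}\to0$ for every $k\ge2$ if and only if $|\alpha_\pi(p,j)|\le1$ for all $p,j$.}

\medskip
For $k=4$ the exponent in (i) is $5/16$. This is smaller than the exponent $9/22$ of Kim and Sarnak \cite{KS} for $m=4$, and the known exponents tend to $1/2$ as $m$ grows.

The proofs turn on the series $\sum_p(|\lp(p)|-1)^2/p$. For $m=2$ its divergence is the source of the savings of Elliott, Moreno and Shahidi \cite{EMS} and of Holowinsky \cite{Hol}, and it is proved by means of symmetric power $L$-functions. Divergence is expected for all $m\ge2$, but we know no proof, and we treat both possibilities.

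If the series diverges, then the distribution of the mean square among residue classes is nearly singular to most of its translates, as in Kakutani's theorem on product measures \cite{Kak}. This alone makes the $U^3$ norm small. If the series converges, together with a similar series over higher prime powers, then we are close to the setting of the mean value theorems of Elliott \cite{Ell} and Daboussi \cite{Dab}. Large values of $\lp$ are then negligible, and what remains is an integral of bounded multiplicative functions, to which \cite{FH} applies.

\section{Gowers norms and multiplicative functions}

\subsection{Gowers norms: concepts and properties}

We quote three known results.

\head{Lemma 2.1.} (Gowers \cite{Gow}). {\it For $k\ge2$, $\|\cdot\|_{U^k}$ is a norm. If the $2^k$ copies of $f$ in \eqref{Uk} are replaced by finitely supported functions $f_\omega$, the resulting sum has modulus at most $\prod_\omega\|f_\omega\|_{U^k}$.}

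\head{Lemma 2.2.} (Frantzikinakis--Host \cite[\S2]{FH}). {\it Let $g$ be multiplicative with $|g|\le1$, and suppose that
\begin{equation}\label{aper}
\sum_p\frac{1-\Re\,g(p)\overline{\chi(p)}p^{-it}}{p}=\infty
\end{equation}
for every Dirichlet character $\chi$ and every $t\in\R$. Then $\|g\|_{U^k[N]}\to0$ for every $k\ge2$.}

\medskip
Condition \eqref{aper} is equivalent to aperiodicity, and it asks for no uniformity in $\chi$ or $t$. In the next lemma $d_A$ is the $A$-fold divisor function. The lemma is a special case of Henriot's uniform version of the Nair--Tenenbaum bound. Only $K=1$, which is Shiu's theorem, is needed before \S6.

\head{Lemma 2.3.} (Shiu \cite{Shi}, Henriot \cite{Hen}). {\it Let $f$ be multiplicative with $0\le f\le d_A$. Let $b_1,\dots,b_K$ be distinct integers in $[0,N]$, and put $\Delta=\prod_{i<j}(b_i-b_j)$. Then
$$
\sum_{n\le N}\prod_{i=1}^Kf(n+b_i)\ll N\exp\Big(K\sum_{p\le N}\frac{f(p)-1}p\Big)\prod_{p\mid\Delta}\Big(1+\frac1p\Big)^{C},
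$$
where $C$ and the implied constant depend only on $A$ and $K$.}

\subsection{Two inequalities for the norm $U^3$}

For finitely supported $f$, put
$$
S_f(h,\alpha)=\sum_nf(n+h)\overline{f(n)}\,e(n\alpha).
$$
Orthogonality gives
\begin{equation}\label{amb}
\int_0^1|S_f(h,\alpha)|^2\,d\alpha=\sum_n|f(n+h)f(n)|^2,\qquad
\sum_h\int_0^1|S_f(h,\alpha)|^4\,d\alpha=\|f\|_{U^3}^8 .
\end{equation}
For a non-negative function $M$ on $\Z/Q\Z$, define
$$
B_M(h)=\sum_{b\bmod Q}\sqrt{M(b)M(b+h)},\qquad
\Phi(M)=\sum_{a,a'\bmod Q}M(a)M(a')\,B_M(a'-a)^2 .
$$
The functional $\Phi$ is continuous and homogeneous of degree $4$. By the Chinese remainder theorem, $\Phi(M_1M_2)=\Phi(M_1)\Phi(M_2)$ when $M_1$ and $M_2$ have coprime moduli.

\head{Lemma 2.4.} {\it If $\sum_{n\equiv a\,(\mathrm{mod}\,Q)}|f(n)|^2\le M(a)$ for all $a$, then $\|f\|_{U^3}^8\le\Phi(M)$. In particular,}
\begin{equation}\label{U3L2}
\|f\|_{U^3}\le\|f\|_2 .
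\end{equation}

\pf{Proof.} Cauchy's inequality in each residue class gives $|S_f(h,\alpha)|\le B_M(h)$. By \eqref{amb},
$$
\|f\|_{U^3}^8\le\sum_hB_M(h)^2\sum_n|f(n+h)f(n)|^2=\sum_{n,n'}|f(n)|^2|f(n')|^2B_M(n'-n)^2\le\Phi(M).
$$
The case $Q=1$ is \eqref{U3L2}. \done

Inequality \eqref{U3L2} is known; see Eisner and Tao \cite{ET}. The next lemma is the generalized von Neumann inequality of \cite{Gow}, in a form where mean squares replace the supremum norms.

\head{Lemma 2.5.} {\it If $\psi_1,\dots,\psi_4$ are independent in pairs and $f_1,\dots,f_4$ are finitely supported, then}
$$
\bigg|\sum_{z\in\Z^2}\prod_{i=1}^4f_i(\psi_i(z))\bigg|\le\|f_1\|_{U^3}\|f_2\|_2\|f_3\|_2\|f_4\|_2 .
$$

\pf{Proof.} Denote the sum by $\Sigma$. After translating the $f_i$ we may assume that the forms are linear. Choose a basis $u,v$ of $\Z^2$ with $\psi_4(v)=0$. Then $\psi_4(u)\ne0$, and $v_i=\psi_i(v)\ne0$ for $i\le3$. Write $z=xu+yv$ and apply Cauchy's inequality to the sum over $x$. This gives
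\begin{equation}\label{CS}
|\Sigma|^2\le\|f_4\|_2^2\sum_{h\in\Z}\ \sum_{z\in\Z^2}\ \prod_{i=1}^3f_i(\psi_i(z)+hv_i)\overline{f_i(\psi_i(z))}.
\end{equation}
The map $(\psi_1,\psi_2,\psi_3)$ is injective. Let $\Gamma\subset\Z^3$ be the image of $\Z^2$, and let $\Gamma^\perp\subset(\R/\Z)^3$ be its annihilator, with Haar probability measure. The sum over $z$ in \eqref{CS} equals
$$
\int_{\Gamma^\perp}\prod_{i=1}^3S_{f_i}(hv_i,\alpha_i)\,d\alpha .
$$
Since the forms are independent in pairs, no non-zero point of $\Gamma$ lies on a coordinate axis. Hence each coordinate $\alpha_i$ is uniformly distributed on $\R/\Z$.

Apply H\"older's inequality in $(h,\alpha)$ with exponents $4,4,2$, and then let each $hv_i$ range over all of $\Z$. By \eqref{amb}, the double sum in \eqref{CS} is at most $\|f_1\|_{U^3}^2\|f_2\|_{U^3}^2\|f_3\|_2^2$. Now apply \eqref{U3L2} to $f_2$. \done

\section{Automorphic $L$-functions and Rankin--Selberg $L$-functions}

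\subsection{Analytic properties}

Let $N_\pi$ be the arithmetic conductor of $\pi$.

\head{Lemma 3.1.} (Luo--Rudnick--Sarnak \cite{LRS}, M\"uller--Speh \cite{MS}). {\it For all $p$ and $j$ we have $|\alpha_\pi(p,j)|\le p^\theta$, where $\theta=1/2-1/(m^2+1)$.}

\head{Lemma 3.2.} (Godement--Jacquet \cite{GJ}, Jacquet--Shalika \cite{JS1}). {\it The function $L(s,\pi)$ is entire and does not vanish on the line $\sigma=1$.}

\head{Lemma 3.3.} (Jacquet--Shalika \cite{JS2}, Moeglin--Waldspurger \cite{MW}). {\it Let $\pi'$ be another unitary cuspidal representation of $GL_m(\A)$, and let $S$ be a finite set of primes containing those which divide $N_\pi N_{\pi'}$. The product
$$
\prod_{p\notin S}\ \prod_{i,j}\big(1-\alpha_{\pi'}(p,i)\overline{\alpha_\pi(p,j)}\,p^{-s}\big)^{-1}
$$
converges absolutely for $\sigma>1$ and continues meromorphically to $\C$. Its poles on $\sigma=1$ are simple, and they are exactly the points $1+it$ for which $\pi'\otimes|\det|^{it}\cong\pi$.}

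\medskip
Define a multiplicative function $r$ by
$$
D(s)=\sum_{n=1}^\infty\frac{r(n)}{n^s}=\prod_pD_p(s),\qquad D_p(s)=\prod_{i,j}\big(1-\alpha_\pi(p,i)\overline{\alpha_\pi(p,j)}\,p^{-s}\big)^{-1},
$$
using the same formula at the ramified primes. By Lemma 3.1, each $D_p(s)$ is holomorphic and non-zero for $\sigma\ge1$. Comparison of central characters shows that $\pi\otimes|\det|^{it}\cong\pi$ only for $t=0$. Thus the only singularity of $D(s)$ in $\sigma\ge1$ is a simple pole at $s=1$. We denote its residue by $c_\pi$.

By Cauchy's identity, $r(p^\ell)$ is the sum of $|s_\kappa(\alpha_\pi(p,1),\dots,\alpha_\pi(p,m))|^2$ over the partitions $\kappa$ of $\ell$, where $s_\kappa$ is the Schur polynomial. The partition with one part contributes $|\lp(p^\ell)|^2$. Hence
\begin{equation}\label{dom}
r(p)=|\lp(p)|^2,\qquad |\lp(n)|^2\le r(n),
\end{equation}
and in particular $c_\pi>0$.

Put $a_\pi(p^\ell)=\sum_j\alpha_\pi(p,j)^\ell$, so that
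$$
\log D(\sigma)=\sum_p\sum_{\ell\ge1}\frac{|a_\pi(p^\ell)|^2}{\ell p^{\ell\sigma}}\qquad(\sigma>1).
$$
Dropping the terms with $\ell\ge2$ and using $D(\sigma)\ll\zeta(\sigma)$, we get
\begin{equation}\label{upper}
\sum_p\frac{|\lp(p)|^2-1}{p^\sigma}\le O(1)\qquad(1<\sigma\le2).
\end{equation}
Also, by Cauchy's inequality,
\begin{equation}\label{powers}
\sum_p\sum_{\ell\ge2}\frac{|a_\pi(p^\ell)|}{\ell p^\ell}\le\big(\log D(5/4)\big)^{1/2}\Big(\sum_p\sum_{\ell\ge2}p^{-3\ell/4}\Big)^{1/2}<\infty .
\end{equation}

\subsection{Rankin--Selberg coefficients in residue classes}

Write $T_p=\sum_{\ell\ge2}r(p^\ell)p^{-\ell}$, so that $D_p(1)=1+|\lp(p)|^2/p+T_p$. Define a probability distribution on $\Z/p^2\Z$ by
\begin{equation}\label{nu}
\nu_p(a)=\frac1{D_p(1)}\times
\begin{cases}
1/(p^2-p)&\text{if }p\nmid a,\\
|\lp(p)|^2/(p^2-p)&\text{if }p\,\|\,a,\\
T_p&\text{if }p^2\mid a.
\end{cases}
\end{equation}

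\head{Lemma 3.4.} {\it Let $\mathcal P$ be a finite set of primes not dividing $N_\pi$, and let $Q=\prod_{p\in\mathcal P}p^2$. For every integer $a$,
$$
\lim_{N\to\infty}\frac1N\sum_{\substack{n\le N\\ n\equiv a\,(\mathrm{mod}\,Q)}}r(n)=c_\pi\prod_{p\in\mathcal P}\nu_p(a).
$$
In particular,}
\begin{equation}\label{mean}
\sum_{n\le N}r(n)\sim c_\pi N .
\end{equation}

\pf{Proof.} Put $H=\prod_{p\in\mathcal P}D_p(1)$, and consider $\sum_nr(n)\chi(n)n^{-s}$ for a character $\chi$ modulo $Q$. If $\chi$ is principal, the only singularity in $\sigma\ge1$ is a simple pole at $s=1$, with residue $c_\pi/H$. If $\chi$ is not principal, then $\pi\otimes\chi$ is ramified at some prime of $\mathcal P$ while $\pi$ is not. By Lemmas 3.1 and 3.3 the series is then holomorphic in $\sigma\ge1$. Since $r\ge0$, orthogonality of characters and the Wiener--Ikehara theorem give
\begin{equation}\label{red}
\sum_{\substack{n\le x\\ n\equiv b\,(\mathrm{mod}\,Q)}}r(n)\sim\frac{c_\pi x}{H\varphi(Q)}\qquad\text{for }(b,Q)=1 .
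\end{equation}
The case $Q=1$ is \eqref{mean}.

Write a general $n$ as $dn'$, where $d$ has all its prime factors in $\mathcal P$ and $(n',Q)=1$. Apply \eqref{red} to $n'$ and sum over $d$. Dominated convergence applies, by \eqref{mean} and because $\sum_dr(d)/d=H$. It follows that the required limit is $c_\pi$ times the probability that $db\equiv a\pmod Q$, where $b$ is a uniformly distributed unit and $d$ is chosen independently with probability $r(d)/(dH)$.

This distribution is invariant under multiplication by units. An orbit of the unit group is specified by prescribing $\min(\mathrm{ord}_p(a),2)$ for each $p\in\mathcal P$. The exponents $\mathrm{ord}_p(d)$ are independent, and $\mathrm{ord}_p(d)=\ell$ with probability $r(p^\ell)p^{-\ell}/D_p(1)$. Hence the distribution is the product of the $\nu_p$. \done

\section{The norm $U^3$ for automorphic $L$-functions}

We now prove the main result.

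\head{Theorem 4.1.} {\it As $N\to\infty$, we have $\|\lp\|_{U^3[N]}\to0$ and $\|\mu\lp\|_{U^3[N]}\to0$.}

\medskip
Let $F$ denote either $\lp$ or $\mu\lp$, and put
$$
E_p=\frac{(|\lp(p)|-1)^2}{p}+T_p,\qquad E=\sum_pE_p\in[0,\infty].
$$
Each $E_p$ is finite by Lemma 3.1. We treat the cases $E=\infty$ and $E<\infty$ separately.

\subsection{The divergent case}

\head{Lemma 4.2.} {\it If $p\ge3$ and $D_p(1)\le2$, then $\Phi(\nu_p)\le\exp(-E_p/16+1/p^2)$.}

\pf{Proof.} Write $B=B_{\nu_p}$. Since $\nu_p$ has total mass $1$, we have $0\le B\le1$ and
$$
2\big(1-B(h)\big)=\sum_{b\bmod p^2}\Big(\sqrt{\nu_p(b)}-\sqrt{\nu_p(b+h)}\Big)^2 .
$$
Let $p\nmid h$, and keep only the terms with $p\mid b$. In these $b+h$ is a unit. By \eqref{nu} and the inequality $(x-y)^2\ge x^2/2-y^2$,
$$
2\big(1-B(h)\big)\ge\frac1{D_p(1)}\bigg\{\frac{(|\lp(p)|-1)^2}p+\Big(\sqrt{T_p}-\frac1{\sqrt{p^2-p}}\Big)^2\bigg\}\ge\frac{E_p}4-\frac2{p^2}.
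$$
The zero class modulo $p$ has mass $1-1/D_p(1)\le1/2$, and every other class modulo $p$ has mass at most $1/(p-1)\le1/2$. Therefore the pairs $(a,a')$ with $p\nmid a'-a$ have total mass at least $1/2$. Hence
$$
1-\Phi(\nu_p)\ge\sum_{a,a'}\nu_p(a)\nu_p(a')\big(1-B(a'-a)\big)\ge\frac12\max\Big(0,\frac{E_p}8-\frac1{p^2}\Big),
$$
and the lemma follows. \done

\pf{Proof of Theorem 4.1 when $E=\infty$.} By Lemma 3.1, $D_p(1)\le(1-p^{2\theta-1})^{-m^2}$, which tends to $1$. Fix $p_0>2N_\pi$ such that $D_p(1)\le2$ for $p\ge p_0$. Given $y$, let $\mathcal P$ be the set of primes in $[p_0,y]$, and let $Q=\prod_{p\in\mathcal P}p^2$.

By \eqref{dom}, Lemma 2.4 applies to $F1_{[1,N]}$ with $M(a)$ equal to the sum of $r(n)$ over $n\le N$, $n\equiv a\pmod Q$. Let $N\to\infty$ with $y$ fixed. Lemmas 3.4 and 4.2 give
$$
\limsup_{N\to\infty}\|F\|_{U^3[N]}^8\le c_\pi^4\prod_{p\in\mathcal P}\Phi(\nu_p)\le c_\pi^4\exp\Big(1-\frac1{16}\sum_{p_0\le p\le y}E_p\Big).
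$$
The right-hand side tends to $0$ as $y\to\infty$. \done

\subsection{The convergent case}

We first show that the large values of $\lp$ carry a negligible part of the mean square.

\head{Lemma 4.3.} {\it Suppose that $E<\infty$. Then
\begin{equation}\label{lin}
\sum_{p\le x}\frac{|\lp(p)|-1}p\le O(1)\qquad(x\ge3),
\end{equation}
and}
\begin{equation}\label{UI}
\eta(V):=\sup_{N\ge1}\frac1N\sum_{\substack{n\le N\\ |\lp(n)|>V}}|\lp(n)|^2\to0\qquad(V\to\infty).
\end{equation}

\pf{Proof.} There are three steps.

\step{First step.} Put $\sigma=1+1/\log x$ and $w_p=1_{p\le x}-p^{1-\sigma}$. Then $|w_p|\le1$, and Chebyshev's estimates give
\begin{equation}\label{wp}
\sum_p|w_p|/p\ll1 .
\end{equation}
By Cauchy's inequality, $\sum_p(|\lp(p)|-1)w_p/p\ll E^{1/2}$. Since $t-1\le(t^2-1)/2$ for real $t$, the bound \eqref{upper} gives $\sum_p(|\lp(p)|-1)p^{-\sigma}\le O(1)$. Adding these two estimates proves \eqref{lin}.

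\step{Second step.} Call a prime power $p^\ell$ good if $\ell=1$ and $|\lp(p)|\le2$, and bad otherwise. Call an integer good if every prime power exactly dividing it is good, and bad if every such prime power is bad. The integer $1$ is both.

Let $f(a)=|\lp(a)|^4$ for good $a$, and $f(a)=0$ otherwise. Then $f$ is multiplicative and $f\le d_{16}$. For every prime $p$, good or bad,
$$
f(p)-1\le4(|\lp(p)|-1)+11(|\lp(p)|-1)^2 .
$$
Lemma 2.3 with $K=1$, together with \eqref{lin} and $E<\infty$, yields
\begin{equation}\label{four}
\sum_{\substack{a\le x\\ a\text{ good}}}|\lp(a)|^4\ll x .
\end{equation}

\step{Third step.} If $|\lp(p)|>2$, then $|\lp(p)|^2\le4(|\lp(p)|-1)^2$. With \eqref{dom}, this shows that the sum of $|\lp(p^\ell)|^2p^{-\ell}$ over the bad prime powers is at most $4E$. Therefore
\begin{equation}\label{bad}
\sum_{b\text{ bad}}\frac{|\lp(b)|^2}b\le e^{4E}.
\end{equation}
Every $n$ factors as $ab$ with $a$ good, $b$ bad and $(a,b)=1$. If $|\lp(n)|>V$, then $|\lp(a)|^2\le|\lp(a)|^4|\lp(b)|^2/V^2$. For each $b$ we estimate the sum over $a\le N/b$ by \eqref{mean} or by \eqref{four}, whichever is better. This gives
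$$
\eta(V)\ll\sum_{b\text{ bad}}\frac{|\lp(b)|^2}b\min\Big(1,\frac{|\lp(b)|^2}{V^2}\Big).
$$
Now \eqref{UI} follows from \eqref{bad} by dominated convergence. \done

For $V\ge2$ choose a smooth function $W:[0,\infty)\to[0,1]$, with compact support in $(0,\infty)$ and equal to $1$ on $[1/V,V]$. Put
$$
F_V(n)=F(n)\,W(|F(n)|).
$$
This truncation is no longer multiplicative, but it is an integral of multiplicative functions.

\head{Lemma 4.4.} {\it Suppose that $E<\infty$. For fixed $V$ and $k\ge2$, we have $\|F_V\|_{U^k[N]}\to0$.}

\pf{Proof.} By Fourier inversion in the variable $\log y$, there is an integrable function $G$ with $yW(y)=\int_\R G(\tau)y^{i\tau}\,d\tau$ for $y>0$. Define
$$
g_\tau(n)=F(n)|F(n)|^{i\tau-1},
$$
with $g_\tau(n)=0$ when $F(n)=0$. Then $g_\tau$ is multiplicative, $|g_\tau|\le1$, and $F_V=\int_\R G(\tau)g_\tau\,d\tau$. Hence
$$
\|F_V\|_{U^k[N]}\le\int_\R|G(\tau)|\,\|g_\tau\|_{U^k[N]}\,d\tau .
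$$
The norms under the integral are $O_k(1)$. By dominated convergence and Lemma 2.2, it suffices to prove \eqref{aper} for each $g_\tau$.

Suppose that \eqref{aper} fails for some $\tau$, $\chi$ and $t$. Since $|g_\tau|\le1$, the series $\sum_p|g_\tau(p)-\chi(p)p^{it}|^2/p$ then converges. For $y>0$ we have $|y^{i\tau}-y|\ll_\tau|y-1|$, as one sees by treating $y<1/2$ and $y\ge1/2$ separately. Thus $|g_\tau(p)-F(p)|^2\ll_\tau(|\lp(p)|-1)^2$, and $E<\infty$ implies
$$
\sum_p\frac{|F(p)-\chi(p)p^{it}|^2}p<\infty .
$$
Here $F(p)=\pm\lp(p)$, with a sign independent of $p$. By Cauchy's inequality, as $\sigma\to1^+$,
\begin{equation}\label{blow}
\sum_p\frac{\lp(p)\overline{\chi(p)}}{p^{\sigma+it}}=\pm\log\frac1{\sigma-1}+O\bigg(\sqrt{\log\frac1{\sigma-1}}\bigg).
\end{equation}
The real part of the left-hand side is $\log|L(\sigma+it,\pi\otimes\bar\chi)|+O(1)$, by \eqref{powers} and by Lemma 3.1 at the finitely many primes dividing $N_\pi$ or the modulus of $\chi$. This is bounded as $\sigma\to1^+$, by Lemma 3.2 for $\pi\otimes\bar\chi$. We have contradicted \eqref{blow}. \done

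\pf{Proof of Theorem 4.1 when $E<\infty$.} We have $|F-F_V|\le|F|\le|\lp|$, and $F-F_V$ vanishes where $1/V\le|F|\le V$. By \eqref{U3L2},
$$
\|F-F_V\|_{U^3[N]}^2\le\frac1N\sum_{n\le N}|F(n)-F_V(n)|^2\le V^{-2}+\eta(V).
$$
Lemma 4.4 and the triangle inequality give $\limsup_N\|F\|_{U^3[N]}^2\le V^{-2}+\eta(V)$. Let $V\to\infty$ and use \eqref{UI}. This completes the proof of Theorem 4.1. \done

\section{Correlations along four linear forms}

\head{Theorem 5.1.} {\it There is a function $\delta_\pi(N)\to0$ such that
$$
\bigg|\sum_{\substack{z\in\Z^2\\ 1\le\psi_1(z)\le N}}\lp(\psi_1(z))\prod_{i=2}^4f_i(\psi_i(z))\bigg|\le\delta_\pi(N)\,N^{1/2}\,\|f_2\|_2\|f_3\|_2\|f_4\|_2
$$
for all forms $\psi_1,\dots,\psi_4$ independent in pairs and all finitely supported $f_2,f_3,f_4:\Z\to\C$.}

\pf{Proof.} Take $\delta_\pi(N)=\|\lp\|_{U^3[N]}$, and combine Lemma 2.5 with Theorem 4.1. \done

\head{Corollary 5.2.} {\it For $1\le i\le4$, let $\pi_i$ be a unitary cuspidal representation of $GL_{m_i}(\A)$ with $m_i\ge2$. Let $\psi_1,\dots,\psi_4$ be independent in pairs, with fixed linear parts and with constant terms of modulus at most $N$. Let $\mathcal K\subset[-N,N]^2$ be a convex set on which all $\psi_i$ are positive. Then
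$$
\sum_{z\in\mathcal K\cap\Z^2}\ \prod_{i=1}^4\lambda_{\pi_i}(\psi_i(z))=o(N^2),
$$
uniformly in $\mathcal K$ and in the constant terms. In particular, \eqref{4AP} holds.}

\pf{Proof.} On $\mathcal K$ we have $0<\psi_i\le CN$, where $C$ depends only on the linear parts. Fix $J\ge1$ and divide $(0,CN]$ into $J$ half-open intervals of equal length. For two such intervals $I,I'$, call $\{z\in\R^2:\psi_1(z)\in I,\ \psi_2(z)\in I'\}$ a cell.

For a cell contained in $\mathcal K$, apply Lemma 2.5 with $f_1=\lambda_{\pi_1}1_I$, $f_2=\lambda_{\pi_2}1_{I'}$, and $f_i=\lambda_{\pi_i}1_{[1,CN]}$ for $i=3,4$. Since $I$ is the difference of two initial segments, Theorem 4.1 gives $\|f_1\|_{U^3}=o(N^{1/2})$. The other three norms are $O(N^{1/2})$ by \eqref{dom} and \eqref{mean}. These cells therefore contribute $o(N^2)$.

By convexity, only $O(J)$ cells meet $\mathcal K$ without being contained in it. When $N$ is large in terms of $J$, \eqref{dom} and \eqref{mean} give $\sum_{n\in I}|\lambda_{\pi_i}(n)|^2\ll N/J$ for each of our intervals. The maps $(\psi_1,\psi_2)$ and $(\psi_3,\psi_4)$ are injective. By Cauchy's inequality, the points of $\mathcal K$ in these cells contribute
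$$
\ll\big(J\,(N/J)^2\big)^{1/2}\,(N^2)^{1/2}=N^2J^{-1/2}.
$$
As $J$ is arbitrary, the corollary follows. \done

\section{Higher norms and the Generalized Ramanujan Conjecture}

\head{Theorem 6.1.} {\it {\rm(i)} If $\|\lp\|_{U^k[N]}$ is bounded in $N$ for some $k\ge2$, then $|\alpha_\pi(p,j)|\le p^{(k+1)/2^k}$ for all $p,j$.

{\rm(ii)} We have $\|\lp\|_{U^k[N]}\to0$ for every $k\ge2$ if and only if $|\alpha_\pi(p,j)|\le1$ for all $p,j$.}

\pf{Proof.} (i) In Lemma 2.1 take $f_0=\lp1_{[1,N]}$, and let every other $f_\omega$ be the indicator function of the point $N$, which has norm $1$. Since $k\ge2$, the conditions $n+\omega\cdot h=N$ for all $\omega\ne0$ force $h=0$ and $n=N$. Hence
$$
|\lp(N)|\le N^{(k+1)/2^k}\|\lp\|_{U^k[N]}\ll N^{(k+1)/2^k}.
$$
The series $\sum_\ell\lp(p^\ell)X^\ell=\prod_j(1-\alpha_\pi(p,j)X)^{-1}$ therefore converges for $|X|<p^{-(k+1)/2^k}$. This proves (i).

(ii) Necessity follows from (i) on letting $k\to\infty$. Conversely, suppose that $|\alpha_\pi(p,j)|\le1$ for all $p,j$. Then $|\lp|\le d_m$ and $\sum_pT_p<\infty$. Fix $k$, put $K=2^k$, and allow implied constants to depend on $k$.

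\step{First case: $E=\infty$.} As $|\lp(p)|\le m$, the estimates \eqref{upper} and \eqref{wp} give $\sum_{p\le N}(|\lp(p)|^2-1)/p\le O(1)$. Hence
$$
Y(N):=\sum_{p\le N}\frac{|\lp(p)|-1}p=\frac12\sum_{p\le N}\frac{|\lp(p)|^2-1}p-\frac12\sum_{p\le N}\frac{(|\lp(p)|-1)^2}p\to-\infty .
$$
We estimate \eqref{Uk} for $\lp1_{[1,N]}$ by absolute values. Only $h\in[-N,N]^k$ occur. There are $O(N^{k-1})$ such $h$ for which two of the numbers $\omega\cdot h$ coincide, and by the divisor bound they contribute $O(N^{k+1/2})$.

Put $\rho(b)=\prod_{p\mid b}(1+1/p)^C$, with $C$ as in Lemma 2.3. For each remaining $h$, that lemma, after a translation of $n$, bounds the sum over $n$ by
$$
\ll Ne^{KY(N)}\prod_{\omega\ne\omega'}\rho\big((\omega-\omega')\cdot h\big).
$$
Each form $(\omega-\omega')\cdot h$ has size at most $kN$ and takes any given value $O(N^{k-1})$ times. Every power of $\rho$ has bounded mean. By H\"older's inequality, the sum of the last product over $h$ is therefore $O(N^k)$. Thus
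$$
\|\lp\|_{U^k[N]}^{K}\ll e^{KY(N)}+N^{-1/2}\to0 .
$$

\step{Second case: $E<\infty$.} Put $q=K+1$. For $0\le t\le m$ we have $t^q-1=q(t-1)+O((t-1)^2)$. Apply Lemma 2.3, with a single shift, to $|\lp|^q\le d_{m^q}$. By \eqref{lin},
$$
\sum_{n\le N}|\lp(n)|^{K+1}\ll N .
$$
Take $F=\lp$ in Lemma 4.4. The inequality between the arithmetic and geometric means, applied to the product in \eqref{Uk}, gives
$$
\|F-F_V\|_{U^k[N]}^K\ll\frac1N\sum_{n\le N}|F(n)-F_V(n)|^K\ll V^{-K}+V^{-1}.
$$
Since $\|F_V\|_{U^k[N]}\to0$ for each $V$, we conclude that $\|\lp\|_{U^k[N]}\to0$. \done

\end{document}
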